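\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\CPI}{C_{\mathsf{PI}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\result}[1]{\begin{center}\fbox{\parbox{0.92\textwidth}{#1}}\end{center}}

\title{Exact simulation of billiards and subquadratic sampling of network flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

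\begin{document}
\maketitle

\begin{abstract}
We sample a flow in a directed graph with $m$ edges from the density proportional to $\exp(-\sum_e V_e(f_e))$, under arbitrary demands and capacities, for convex costs $V_e$ whose epigraphs come with self-concordant barriers. From a cold start, the algorithm reaches total variation error $\eps$ in $m^{3/2+o(1)}\polylog(R/\eps)$ expected operations on real numbers, where $R$ bounds the magnitude of the data. No condition number appears. This matches, up to $m^{o(1)}$, the bound of Daitch and Spielman for finding a minimum-cost flow. The earlier sampling guarantees known to us are at least quadratic in $m$, even for the uniform distribution on a flow polytope. The algorithm simulates an accelerated billiard exactly, at almost linear cost per unit of time, using a new sparse frame for the space of circulations. We also estimate volumes and normalizing constants in $m^{2+o(1)}\eps^{-2}\polylog(R/\eps)$ operations.
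\end{abstract}

\section{Introduction}

A guiding question in log-concave sampling is whether drawing from $e^{-V}$ can be made as cheap as minimizing $V$. Convex optimization offers two standards of comparison. For a black-box objective, accelerated methods use about $\sqrt\kappa$ gradients, where $\kappa$ is the condition number. For a structured objective, interior point methods remove the condition number altogether and exploit sparsity. This paper concerns the second standard.

Its classical test case is network flow. Let $B$ be the incidence matrix of a directed multigraph with $m$ edges, and put
\begin{equation}\label{eq:target}
\cP=\{f\in\R^m: Bf=b,\ 0\le f_e\le u_e\},\qquad
\pi(df)\propto \exp\Bigl(-\sum_e V_e(f_e)\Bigr)\mathbf 1_{\cP}(f)\,df ,
\end{equation}
with each $V_e$ convex. This family contains the uniform distributions on flow polytopes, on transportation polytopes with arbitrary cell bounds and structural zeros, and on all faces of the Birkhoff polytope. It also contains posteriors for link flows that are measured with Gaussian or Laplace noise. Linear costs can be minimized over $\cP$ in time $\widetilde O(m^{3/2})$ by an interior point method \cite{DS}, and in time $m^{1+o(1)}$ by more recent techniques \cite{CKL}. We show that sampling attains the first of these bounds.

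\subsection{Background}

\paragraph{Acceleration and exact simulation.}
Kinetic dynamics for a log-concave target relax in a time of the order of the square root of the Poincar\'e constant \cite{CLW,EL}. Chen, Chewi, Rakhlin and Zhang \cite{CCRZ} turned this into a high-accuracy algorithm. They simulate the underdamped Langevin diffusion by rejection sampling on path space, and use $\widetilde O(\kappa^{2/3}d^{1/3})$ gradients in dimension $d$. Later work obtained $\widetilde O(\sqrt\kappa\,d^{1/4})$ from a warm start \cite{CCLZ,YGC}. For $\kappa=2$, the complexity is now known to be subpolynomial \cite{OAI} and superpolylogarithmic \cite{ZS} in $d$.

These bounds do not apply to \eqref{eq:target}, where $\kappa=\infty$. Moreover, a black-box method needs on the order of $d$ gradients even for ill-conditioned Gaussians \cite{CDL}, and therefore needs quadratic time.

\paragraph{Barrier methods.}
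Samplers for polytopes avoid conditioning by working in the geometry of a barrier \cite{KN,LV18,GKV,KV}. The mirror Langevin algorithm of \cite{CCRZ} follows the same principle. The iteration count for a polytope with $m$ constraints was recently reduced to $\widetilde O(m)$ \cite{GSTY}. An iteration updates every coordinate, so the running time on a sparse network is again at least quadratic.

\subsection{Contributions}

The hypotheses and the model of computation are stated in Section~\ref{sec:prelim}. The parameter $R$ bounds the capacities, the costs, and the inverse slack of one feasible flow.

\result{\textbf{Result 1:} For every network, a sample within total variation distance $\eps$ of \eqref{eq:target} can be drawn from a cold start in $m^{3/2+o(1)}\polylog(R/\eps)$ expected operations.}

\result{\textbf{Result 2:} The normalizing constant of \eqref{eq:target}, and in particular the volume of any flow polytope, can be estimated to relative error $\eps$ in $m^{2+o(1)}\eps^{-2}\polylog(R/\eps)$ operations.}

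As in \cite{CCRZ}, we keep the accelerated rate by following a continuous-time process without discretization error. The proof has three parts.

\begin{enumerate}
\item \emph{A billiard that runs for total time $\widetilde O(\sqrt m)$.} We add a barrier with weight $\lambda\in[1/m,1]$. Halving $\lambda$ takes about $\sqrt{\lambda m}$ annealing steps. By acceleration each step takes time about $\lambda^{-1/2}$, and the two powers of $\lambda$ cancel. We represent the barrier by one extra coordinate per edge. The dynamics is then a billiard with parabolic flights, and the slacks of its walls are independent standard exponential variables.

\item \emph{Exact simulation in almost linear time.} Unit time may contain on the order of $m$ collisions, so we cannot scan all walls after each one. However, only about $\tau m$ walls are within reach during a window of length $\tau$. Bisecting time and discarding the other walls leaves about $m$ checks per dyadic scale.

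\item \emph{A sparse frame for circulations.} Each check must be cheap, although the velocity has to conserve flow and adapt to very different edge scales. For arbitrary edge weights, we construct circulations whose Gaussian combination dominates the ideal velocity covariance, has almost linear energy, and uses each edge only $m^{o(1)}$ times. The sampler solves no Laplacian system.
\end{enumerate}

The results have two limitations. We count operations on real numbers, including exact collision times with a single wall, and we do not analyze rounding errors. We also do not reach the almost linear time that is known for optimization.

\subsection{Related work}

\paragraph{Billiards.}
The billiard walk was proposed as a sampler in \cite{GP}. Accelerated convergence under specular reflection was proved in \cite{EL}; see also \cite{DFZ}, and \cite{LPST} for a use in the membership oracle model. We give a short proof for our piecewise smooth domain, based on the test function of \cite{DMS}. Discarding distant walls is a multiscale version of the neighbor lists of molecular dynamics \cite{Ver}.

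\paragraph{Annealing.}
Our schedule is of the type introduced for Gaussian cooling \cite{CV} and adapted to barriers in \cite{LV18,KV}. Replacing a logarithmic barrier by a small negative power is borrowed from \cite{CKL}.

\paragraph{Graph algorithms.}
Fundamental cycles of a low-stretch tree are used to solve Laplacian systems in \cite{KOSZ}. They have the spectral properties that we need, but a tree edge can lie on almost all of them. We remove this overlap by alternating contraction with low-congestion spanners, following the pattern of \cite{CKL}.

\paragraph{Contingency tables.}
Sampling integer tables and flows by rounding continuous samples goes back to \cite{DKM,CDR}.

\section{Preliminaries}\label{sec:prelim}

The flow on a bridge is constant, so we delete all bridges. We allow loops and parallel edges, and assume $m\ge2$ and $\eps\in(0,\frac12]$.

\begin{assumption}\label{as}
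For some $R\ge2$, every edge has $u_e\le R$ and a continuous convex cost $V_e:[0,u_e]\to[0,R]$. We are given $f^0\in\cP$ with $1/R\le f^0_e\le u_e-1/R$ for all $e$. We are also given a self-concordant barrier with parameter $O(1)$ for each epigraph $\{(f,y):0\le f\le u_e,\ y\ge V_e(f)\}$.
\end{assumption}

Such barriers always exist \cite{NN}. For linear or convex quadratic costs one can take $-\log[f\,(u_e-f)(y-V_e(f))]$.

For integer data, $f^0$ can be computed. A maximum flow and the strong components of its residual graph identify the edges that are at a bound in every feasible flow, and we delete these edges. An average of $2m$ integral flows then has slack at least $1/(2m)$ everywhere. A second maximum flow finds a point with this slack.

\paragraph{Model of computation.}
We charge unit cost for arithmetic, elementary functions, uniform and Gaussian variables, and evaluations of an edge barrier and its first two derivatives. We charge $\polylog(mR/\eps)$ for finding the first time at which a parabola meets one wall of \eqref{eq:Omega} below. This problem involves at most five coordinates. For linear or quadratic costs it asks for the first positive root of a univariate polynomial of degree $O(\log(mR/\eps))$.

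\paragraph{Barriers.}
Let $\phi$ be a $\nu$-self-concordant barrier for a convex body $K$, and write $\|v\|_z^2=v^\top\nabla^2\phi(z)v$. We use the following facts \cite{NN}, for $z\in\operatorname{int}K$ and $z'\in K$.
\begin{itemize}
\item[(B1)] If $\|v\|_z<1$, then $z+v\in\operatorname{int}K$. If $\|z'-z\|_z\le\frac12$, then $\|\cdot\|_{z'}$ and $\|\cdot\|_z$ agree within a factor $2$.
\item[(B2)] If $z\pm v\in K$, then $\|v\|_z\le\nu+2\sqrt\nu$.
\item[(B3)] $|\ip{\nabla\phi(z)}{v}|\le\sqrt\nu\,\|v\|_z$ and $\ip{\nabla\phi(z)}{z'-z}\le\nu$.
\item[(B4)] $\phi(z+(1-\eta)(z'-z))\le\phi(z)+\nu\log(1/\eta)$ for $0<\eta\le1$.
\end{itemize}

\paragraph{Log-concave measures.}
Let $\mu\propto e^{-U}$ be log-concave in dimension $n$, with Poincar\'e constant $\CPI$.
\begin{itemize}
\item[(L1)] If $\nabla^2U\succ0$ in the interior of the support, then $\Var_\mu F\le\E_\mu\sup_v (\partial_vF)^2/(v^\top\nabla^2U\,v)$ \cite{BL}.
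\item[(L2)] $\CPI\le C\sup\Var_\mu F$, where $F$ ranges over $1$-Lipschitz functions \cite{Mil}.
\item[(L3)] $\Var_\mu U\le n$ \cite{FMW}.
\item[(L4)] If $n\le4$ and $\mu$ is isotropic, then its density is at most $Ce^{-c|z|}$ and its support contains the centered ball of radius $c$ \cite{LV07}.
\item[(L5)] Every $a$ in the domain of the Neumann generator $\mathcal L=\Delta-\ip{\nabla U}{\nabla}$ satisfies $\E_\mu\|\nabla^2a\|_{\rm F}^2\le\E_\mu(\mathcal La)^2$. This is Bochner's inequality, and it needs no smoothness of the boundary \cite[Corollary 3.3.9]{Gig}.
\end{itemize}

\subsection{Standard form}

We make the potential linear, and we add coordinates that will provide an explicit starting distribution. Put
\[
Y=R+2+\log(20m/\eps),\qquad W=40mY/\eps .
\]
Give each edge a coordinate $y_e\in[V_e(f_e),Y]$, with reference value $y^0_e=R+1$. Fix a spanning forest. The \emph{free coordinates} are all the $y_e$, together with the $f_e$ off the forest. There are $n_0\le2m$ of them, and they determine the remaining flows. For each free coordinate $\zeta$, add a coordinate $\omega_\zeta$ subject to $|\zeta-\zeta^0|\le\omega_\zeta\le W$, with reference value $W/2$.

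The coordinates that belong to edge $e$ form a block $x_e$, which ranges over a convex body $K_e$ of dimension at most $4$. This body has diameter at most $2W$ and contains the ball of radius $1/R$ about the reference point $x_e^0$. Adding logarithms of the new linear constraints gives a barrier $\phi_e$ for $K_e$ with parameter $\nu=O(1)$. From now on, constants may depend on $\nu$.

Let $\cK=\{x\in\prod_eK_e:Bf=b\}$, with Lebesgue measure in the coordinates $(\zeta,\omega)$. Its dimension is at most $4m$. Define $\theta_\star$ by $\ip{\theta_\star}{x}=\sum_ey_e$. Integrating out $y$ and $\omega$ gives
\begin{equation}\label{eq:marginal}
1-\frac{\eps}{10}\le \frac{\int e^{-\ip{\theta_\star}{x}}\,dy\,d\omega}{W^{n_0}\,e^{-\sum_eV_e(f_e)}}\le1\qquad\text{for all }f\in\cP .
\end{equation}

\subsection{Regularized targets}

Let $L=\lceil C_0\log(mR/\eps)\rceil$ for a large constant $C_0$. We call a quantity \emph{negligible} if it is at most $(mR/\eps)^Ce^{-cL}$, with $C$ and $c$ independent of $C_0$. Define
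\[
\psi_e=\exp\Bigl(\frac{\phi_e-\phi_e(x^0_e)}{L}\Bigr),\qquad \Psi(x)=\sum_e\psi_e(x_e),\qquad
\mu_{\lambda,\theta}\propto e^{-\lambda\Psi(x)-\ip\theta x}\,\mathbf 1_\cK .
\]
We always have $0\le\lambda\le2$ and $\|\theta\|_\infty\le200mR$. By \eqref{eq:marginal}, it suffices to sample $\mu_{0,\theta_\star}$.

\begin{lemma}[The regularizer]\label{lem:psi}
The following hold.
\begin{enumerate}
\item[(i)] $\psi_e\ge\frac12$, $\ \nabla^2\psi_e\succeq\nabla^2\phi_e/(2L)$, and $\nabla\psi_e\nabla\psi_e^\top\preceq\psi_e\nabla^2\psi_e$.
\item[(ii)] Under $\mu_{\lambda,\theta}$, the event $\max_e\psi_e>2$ has negligible probability, and $\E\max_e\psi_e\le3$. If $\lambda>0$, then $\Var\Psi\le3m/\lambda$.
\item[(iii)] If $s\ge2$ and $\psi_e(z)\le s$, then $|v|/(2W)\le\|v\|_z\le s^{CL}|v|$.
\end{enumerate}
\end{lemma}

Let $\bar x$ be the mean of $\mu=\mu_{\lambda,\theta}$. A point $\hat x$ is a \emph{center} for $\mu$ if $\|\hat x_e-\bar x_e\|_{\bar x_e}\le\frac12$ and $\psi_e(\hat x_e)\le2$ for all $e$. Given a center, write $\|\cdot\|_e=\|\cdot\|_{\hat x_e}$, with dual norm $\|\cdot\|^*_e$, and put
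\[
\kappa_e(z)=\bigl(\operatorname{tr}[\nabla^2\phi_e(\hat x_e)^{-1}\nabla^2\phi_e(z)]\bigr)^{1/2},\qquad
\bar\kappa_e(z)=\sup_v\frac{\|v\|_e}{\|v\|_z}.
\]
Thus $\kappa_e(z)$ lies between $\sup_v\|v\|_z/\|v\|_e$ and twice this number.

\begin{lemma}[Marginals]\label{lem:marg}
Let $x\sim\mu_{\lambda,\theta}$ with $\lambda>0$, and fix a center. For every edge $e$ and every $t\ge1$,
\[
\PP(\bar\kappa_e(x_e)>Ct)\le e^{-t},\qquad \PP(\kappa_e(x_e)>t)\le C/t,\qquad \E\|\lambda\nabla\psi_e(x_e)\|_e^*\le C .
\]
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:tools}.

\section{Sparse frames for circulations}\label{sec:frames}

A circulation is a vector in $\ker B$. For weights $w_e>0$, write $\|f\|_w^2=\sum_ew_ef_e^2$. The ideal velocity for our billiard is the standard Gaussian of $(\ker B,\|\cdot\|_w)$, but its covariance is dense. We replace it by a Gaussian that is at least as large in every direction and not much larger on average.

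\begin{definition}
A \emph{$\Gamma$-frame} for $w$ is a list of nonzero circulations $c_j$ such that:
\begin{enumerate}
\item[(a)] every circulation $f$ equals $\sum_jp_jc_j$ for some $p$ with $|p|\le\|f\|_w$;
\item[(b)] $\sum_j\|c_j\|_w^2\le\Gamma m$;
\item[(c)] every edge lies in the support of at most $\Gamma$ of the $c_j$.
\end{enumerate}
\end{definition}

\begin{theorem}[Sparse frames]\label{thm:frame}
Every weighted multigraph has a $\Gamma$-frame with $\Gamma=m^{o(1)}\log^2(m\,w_{\max}/w_{\min})$. It can be computed in expected time $O(\Gamma m)$.
\end{theorem}

The proof is in Appendix~\ref{app:frames}.

\section{The billiard}\label{sec:billiard}

In this section and the next, fix $\mu=\mu_{\lambda,\theta}$ with $1/m\le\lambda\le1$, and fix a center for $\mu$.

\subsection{Dynamics}

The force $-\lambda\nabla\Psi$ cannot be integrated in closed form. We replace it by collisions. Give each edge one more coordinate $r_e$, and let
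\begin{equation}\label{eq:Omega}
\Omega=\{q=(x,r):\ x\in\operatorname{relint}\cK,\ \ g_e(q):=r_e-\lambda\psi_e(x_e)>0\text{ for all }e\}.
\end{equation}
This set is convex, and its walls $\{g_e=0\}$ have linearly independent normals. Let $\tilde\mu\propto\exp(-\ip\theta x-\sum_er_e)$ on $\Omega$. Under $\tilde\mu$, the point $x$ has law $\mu$, and the $g_e$ are independent standard exponentials that are independent of $x$.

We next choose the velocity distribution. Write a vector in block $e$ as $(f,\xi)$, where $f$ is its flow coordinate. Completing the square gives
\[
\|(f,\xi)\|_e^2=w_ef^2+(\xi-fs_e)^\top Q_e(\xi-fs_e).
\]
Take a $\Gamma$-frame for these weights. By Lemma~\ref{lem:psi}(iii), we have $\Gamma=m^{o(1)}L^2$. Let $M$ be the matrix with the following columns:
\begin{itemize}
\item for each circulation $c$ of the frame, the vector with blocks $(c_e,c_es_e)$;
\item for each edge, a $Q_e$-orthonormal basis of its $\xi$-coordinates;
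\item for each edge, the unit vector of $r_e$.
\end{itemize}
The range of $M$ is the tangent space of $\Omega$. By (a), every tangent vector $(v,\rho)$ satisfies
\begin{equation}\label{eq:dominate}
\|(v,\rho)\|_M^2:=\min\{|p|^2:Mp=(v,\rho)\}\le\sum_e\|v_e\|_e^2+|\rho|^2 .
\end{equation}
Let $\sigma_e$ be the sum of $(\|v_e\|_e^2+\rho_e^2)^{1/2}$ over the columns $(v,\rho)$ of $M$. At most $\Gamma+4$ columns meet $(x_e,r_e)$. By (b), (c) and Cauchy--Schwarz,
\begin{equation}\label{eq:sigma}
\sigma_e\ge1,\qquad\sum_e\sigma_e\le(\Gamma+4)m .
\end{equation}

Between collisions, the billiard follows
\[
\dot q=Mp,\qquad\dot p=-M^\top(\theta,\mathbf 1).
\]
When $g_e$ reaches zero, $p$ is reflected in the hyperplane orthogonal to $n_e=M^\top\nabla g_e$. The component of $p$ in $\ker M$ never changes and has no effect. So this is the ordinary billiard under a constant force, in the Euclidean norm $\|\cdot\|_M$.

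We use the standard facts about billiard flows \cite[Chapter 6]{CFS}. The flow is time reversible and preserves $\tilde\mu\otimes\mathsf N(0,I)$. Almost every trajectory has finitely many collisions in finite time, each with a single wall. In stationarity, the intensity of collisions is the flux through the boundary. Since $g_e$ has density one at zero, this means that for every function $G\ge0$,
\begin{equation}\label{eq:flux}
\E\sum_{\text{collisions with }e\text{ in }[0,t]}\bigl(G(p^-)+G(p^+)\bigr)=t\,\E\bigl[\,|\ip{n_e}{p}|\,G(p)\bigr].
\end{equation}
Here $p^\mp$ are the momenta before and after the collision. By Lemma~\ref{lem:marg}, $\E|n_e|\le C\sigma_e$.

Let $\mathsf T$ be the following reversible kernel on $\Omega$. With probability $\frac12$, stay in place. Otherwise draw $p\sim\mathsf N(0,I)$ and $t\sim\mathsf{Unif}[0,T]$, and run the billiard for time $t$.

\subsection{Analysis}

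\begin{proposition}[Poincar\'e inequality]\label{prop:PI}
In the norm $\|\cdot\|_M$, we have $\CPI(\tilde\mu)\le CL^3/\lambda$.
\end{proposition}

\begin{proposition}[Acceleration]\label{prop:gap}
If $T\ge2\sqrt{\CPI(\tilde\mu)}$, then $\mathsf T$ has spectral gap at least $1/48$.
\end{proposition}

The proofs are in Appendix~\ref{app:billiard}. From now on, $T=C(L^3/\lambda)^{1/2}$.

\section{Exact simulation}\label{sec:sim}

\subsection{Algorithm}

Write $q(s)=q(0)+Mz(s)$ with $\dot z=p$. We store each $z_j$ as a quadratic polynomial in $s$, and change it only when a collision changes $p_j$. Reading the current parabola of $(x_e,r_e)$ costs $O(\Gamma)$, and so does a reflection.

We say that edge $e$ is \emph{safe} for a window $[s,s+\tau]$ if, at time $s$,
\begin{equation}\label{eq:test}
6\sqrt\nu\,L\,\sigma_e\,\tau\,\bigl(1+\kappa_e(x_e)\bigr)<\min\{g_e,1\}.
\end{equation}
Let $J=\lceil C_1L^2\rceil$ for a large constant $C_1$. To simulate the interval $[0,t]$, we call the following procedure with $s=0$, $j=0$ and the set of all edges.

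\result{\textbf{Algorithm 1:} $\textsc{Advance}(s,j,S)$, with $\tau=2^{-j}t$.
\begin{enumerate}
\item Let $S'$ be the set of edges in $S$ that are not safe for $[s,s+\tau]$.
\item If $|S'|\le1$, carry out in order the collisions during $[s,s+\tau]$ with the wall in $S'$, if there is one, and return.
\item If $j=J$, declare failure.
\item Call $\textsc{Advance}(s,j+1,S')$, and then $\textsc{Advance}(s+\tau/2,j+1,S')$.
\end{enumerate}}

\subsection{Analysis}

\begin{theorem}[Simulation in almost linear time]\label{thm:sim}
Let $(q(0),p(0))\sim\tilde\mu\otimes\mathsf N(0,I)$ and $t\le T$. There is an event $\mathcal E$, with $\PP(\mathcal E^c)$ negligible, on which Algorithm 1 reproduces the billiard exactly. Moreover,
\[
\E[\text{running time}\cdot\mathbf 1_{\mathcal E}]\le C\,\Gamma^2L^5\,mT=\lambda^{-1/2}\,m^{1+o(1)}L^{O(1)} .
\]
\end{theorem}

The proof is in Appendix~\ref{app:sim}.

\section{Sampling from a cold start}\label{sec:cold}

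\subsection{Algorithm}

\paragraph{Initialization.}
Put $\beta=100mR$, and define $\theta_0$ by $\ip{\theta_0}{x}=\beta\sum_\zeta\omega_\zeta$. For each free coordinate, independently draw $\omega_\zeta$ from the density $\beta^2\omega e^{-\beta\omega}$, and draw $\zeta-\zeta^0$ uniformly from $[-\omega_\zeta,\omega_\zeta]$. Accept with probability $\mathbf 1_\cK(x)\,e^{-\Psi(x)/m}$. An accepted point has law exactly $\mu_{1/m,\theta_0}$. We draw two groups of $\lceil CL\rceil$ such points.

\paragraph{Schedule.}
The parameters then move as follows.
\begin{enumerate}
\item With $\theta=\theta_0$, raise $\lambda$ from $1/m$ to $1$.
\item With $\lambda=1$, scale $\theta$ down until $\|\theta\|_\infty=1/(8mWL)$. Replace it by $\theta_\star/(8mWL)$, and scale this up to $\theta_\star$.
\item With $\theta=\theta_\star$, lower $\lambda$ from $1$ to $1/m$.
\end{enumerate}
A step in $\lambda$ has size $\frac1{8L}\sqrt{\lambda/m}$, and a scaling step multiplies $\theta$ by $1\pm\frac1{8L\sqrt m}$. The last step of each leg may be shorter. Changing $\lambda$ by a factor $2$ takes $O(L\sqrt{\lambda m})$ steps, and the second phase takes $O(L^2\sqrt m)$ steps. Therefore
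\begin{equation}\label{eq:total}
\#\{\text{stages}\}\le\sum_{\text{stages}}\lambda^{-1/2}=O(L^2\sqrt m).
\end{equation}

\paragraph{One stage.}
Use the average of the second group as a center, and build $M$. Give each point of the first group fresh exponential slacks $g_e$, apply $\lceil CL\rceil$ steps of $\mathsf T$, and discard $r$. Then update the second group in the same way, with a center computed from the new first group.

\paragraph{Output.}
Accept each of the final points with probability $\min\{1,e^{\Psi(x)/m-2}\}$. Return the flow of the first accepted point.

\subsection{Analysis}

\begin{theorem}[Sampling network flows]\label{thm:main}
Under Assumption~\ref{as}, there is an algorithm whose output law $\hat\pi$ satisfies $D_{\mathsf{TV}}(\hat\pi,\pi)\le\eps$, and whose expected number of operations is $m^{3/2+o(1)}\polylog(R/\eps)$.
\end{theorem}

The proof is in Appendix~\ref{app:cold}.

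\section{Normalizing constants and integer flows}\label{sec:count}

Let $Z=\int_\cP e^{-\sum_eV_e(f_e)}df$, where $df$ is Lebesgue measure on the flows off a spanning forest. For zero costs, $Z$ is the volume of $\cP$, normalized by the lattice of integer circulations.

\begin{theorem}[Normalizing constants]\label{thm:vol}
Under Assumption~\ref{as}, one can estimate $Z$ within a factor $1\pm\eps$, with probability at least $2/3$, in $m^{2+o(1)}\eps^{-2}\polylog(R/\eps)$ operations.
\end{theorem}

\begin{corollary}[Integer flows]\label{cor:int}
Let $b$ and $u$ be integral with $u_e\le R$, and suppose that $m^2\le f_e^0\le u_e-m^2$ for all $e$. Then the integer points of $\cP$ can be sampled within distance $\eps$ of uniform in the time of Theorem~\ref{thm:main}. They can be counted within a factor $1\pm\eps$ in the time of Theorem~\ref{thm:vol}.
\end{corollary}

The proofs are in Appendix~\ref{app:count}.

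\appendix

\section{Technical tools}\label{app:tools}

\subsection{Proof of Lemma~\ref{lem:psi}}

(i) For $z\in\operatorname{int}K_e$, the segment from $z$ to $x_e^0$ extends by length $1/R$ inside $K_e$. So (B4) gives
\[
\phi_e(x_e^0)\le\phi_e(z)+\nu\log(1+2WR)\le\phi_e(z)+L\log2 ,
\]
which is $\psi_e\ge\frac12$. The other two claims follow from
\[
\nabla^2\psi_e=\frac{\psi_e}{L}\nabla^2\phi_e+\frac1{\psi_e}\nabla\psi_e\nabla\psi_e^\top .
\]

(ii) Let $U=\lambda\Psi+\ip\theta\cdot$ and $\cK_\eta=x^0+(1-\eta)(\cK-x^0)$. By convexity,
\[
U(x^0+(1-\eta)(x-x^0))\le U(x)+\eta\,(U(x^0)-\inf U).
\]
A change of variables gives $\mu_{\lambda,\theta}(\cK_\eta)\ge1-Q\eta$, where $Q=4m+U(x^0)-\inf U\le(mR/\eps)^C$. On $\cK_\eta$, (B4) gives $\max_e\psi_e\le\eta^{-\nu/L}$. Hence
\[
\PP(\max_e\psi_e>s)\le Q\,s^{-L/\nu}\qquad(s>1),
\]
which proves the first two claims. By (i) and Cauchy--Schwarz, $(\partial_v\Psi)^2\le\Psi\cdot v^\top\nabla^2\Psi\,v$. So (L1), applied on the affine hull of $\cK$, gives $\Var\Psi\le\E\Psi/\lambda\le3m/\lambda$.

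(iii) The lower bound follows from (B1) and the bound on the diameter. For the upper bound, write $z=x_e^0+(1-\eta)(z'-x_e^0)$ with $z'\in\partial K_e$. Then $K_e$ contains the ball of radius $\eta/R$ about $z$. By (B2), it suffices to show that $\log(1/\eta)\le CL\log s$, and we may assume $\eta<\frac12$.

Put $\varphi(t)=\phi_e(x_e^0+t(z'-x_e^0))$. By (B1), $\varphi''(t)\ge(1-t)^{-2}$. By (B3), $\varphi'(\frac12)\ge-2\nu$. Integrating twice,
\[
\log\frac1{2\eta}-\nu-1\le\varphi(1-\eta)-\varphi(\tfrac12)\le L\log(2s),
\]
where the last step uses $\psi_e(z)\le s$ and $\psi_e\ge\frac12$. \qed

\subsection{Proof of Lemma~\ref{lem:marg}}

Write $X=x_e$, $\bar z=\E X$ and $K=K_e$, and let $k\le4$ be the dimension of $K$. By (B1), we may replace $\|\cdot\|_e$ by $\|\cdot\|_{\bar z}$. The law of $X$ is log-concave. Its covariance $\Sigma$ is invertible because $e$ is not a bridge. By (L4) and (B2),
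\begin{equation}\label{eq:cov}
\|v\|_{\bar z}\le C\,|\Sigma^{-1/2}v| .
\end{equation}
In particular, $\rho=\|X-\bar z\|_{\bar z}$ has exponential tails on a constant scale.

\emph{First bound.} By (B1), the point $z'=\bar z-(X-\bar z)/\rho$ lies in $K$, and $\bar z=(X+\rho z')/(1+\rho)$. If $\|v\|_X\le1$, then $X\pm v\in K$, and so $\bar z\pm v/(1+\rho)\in K$. Thus (B2) gives $\bar\kappa_e(X)\le C(1+\rho)$.

\emph{Second bound.} Let $0<\eta\le\frac12$. If $X\in\bar z+(1-\eta)(K-\bar z)$, then $X\pm v\in K$ whenever $\|v\|_{\bar z}\le\eta$. In that case (B2) gives $\kappa_e(X)\le C/\eta$. To bound the probability of the opposite case, pass to isotropic polar coordinates. By (L4), a ray that leaves $K$ at radius $a$ contributes at most
\[
C\int_{(1-\eta)a}^ae^{-cr}r^{k-1}dr\le C\eta\,a^ke^{-ca/2}\le C\eta .
\]

\emph{Third bound.} Put $H=\lambda\psi_e$. By Pr\'ekopa's theorem, $X$ has density $\varrho=e^{-H-D}$ with $D$ convex. Let $X_s=X+s(\bar z-X)$ for $0<s<1$. Jensen's inequality and a change of variables give
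\[
\E\log\frac{\varrho(X_s)}{\varrho(X)}\le\log\E\frac{\varrho(X_s)}{\varrho(X)}\le-k\log(1-s).
\]
By convexity, $\E D(X_s)\le(1-s)\E D(X)+sD(\bar z)\le\E D(X)$. Therefore $\E[H(X)-H(X_s)]\le-k\log(1-s)$. Divide by $s$ and let $s\downarrow0$. Monotone convergence gives $\E\ip{\nabla H(X)}{X-\bar z}\le k$.

Finally, apply the second part of (B3) at $X$ to the points $\bar z+v$ with $\|v\|_{\bar z}\le1$. Since $\nabla H=H\nabla\phi_e/L$, we get
\[
\|\nabla H(X)\|_{\bar z}^*\le\ip{\nabla H(X)}{X-\bar z}+\nu H(X)/L .
\]
Take expectations and use Lemma~\ref{lem:psi}(ii). \qed

\section{Proofs from Section~\ref{sec:frames}}\label{app:frames}

We use two results on graphs.

\emph{Low-stretch trees} \cite{AN}. Given a connected graph with edge lengths $w_e$, one can compute in time $\widetilde O(m)$ a spanning tree whose unit fundamental cycles $\chi_e$ satisfy $\sum_{e\text{ off the tree}}\|\chi_e\|_w^2/w_e=\widetilde O(m)$.

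\emph{Low-congestion spanners} (\cite[Theorem 5.1]{CKL} with no updates; see \cite[Section 8]{BCK} for a deterministic version). There is $\gamma=m^{o(1)}$ with the following property. Take an unweighted graph with $N\le m$ edges, $n$ vertices and maximum degree at most $k$. In expected time $\gamma N$, one can compute a subgraph with at most $\gamma n$ edges, and for each edge $e$ a path $P_e$ in the subgraph that joins the ends of $e$. Each path has at most $\gamma$ edges, and each vertex lies on at most $\gamma k$ of the paths.

The second result extends from simple graphs to multigraphs at the cost of a logarithmic factor in $\gamma$. A loop gets the empty path. For each $i$, take one representative of every parallel class whose size is in $[2^i,2^{i+1})$. These representatives form a simple graph of degree at most $k/2^i$. Apply the result to that graph, and give each edge the path of its representative. We may assume $\gamma\ge3$.

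\begin{proof}[Proof of Theorem~\ref{thm:frame}]
We treat each connected component separately, and fix a low-stretch tree. Every circulation is $f=\sum f_e\chi_e$, summed over the edges off the tree. So the vectors $\chi_e/\sqrt{w_e}$ have property (a). Property (a) then also holds for any list with
\begin{equation}\label{eq:psd}
\sum_jc_jc_j^\top\succeq\sum_e\chi_e\chi_e^\top/w_e .
\end{equation}
Split the off-tree edges into $O(\log^2(m\,w_{\max}/w_{\min}))$ classes. On each class, $w_e\in[a,2a)$ and $\|\chi_e\|_w^2\in[h,2h)$ for some $a$ and $h$. For a class $S_0$, we construct a list that dominates $a^{-1}\sum_{S_0}\chi_e\chi_e^\top$. Put
\[
k=\bigl\lceil3\gamma\exp\sqrt{\log m\,\log\gamma}\,\bigr\rceil=m^{o(1)} .
\]

\emph{One round.} Let $S\subseteq S_0$ have $N>k$ edges. List their $2N$ endpoints, with multiplicity, in the order in which an Euler tour of the tree first visits them. Cut the list into consecutive groups of size $k$, where the last group may be smaller. Each group spans a segment of the tour, and this segment contains the tree path between any two members of the group. Each tree edge belongs to at most two segments.

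Contract each group to a vertex. Then $S$ becomes a multigraph with at most $3N/k$ vertices and maximum degree at most $k$. Let $S'\subseteq S$ and $(P_e)_{e\in S}$ be its spanner and paths, so that $|S'|\le3\gamma N/k$. Define
\[
\ell_e=\chi_e-\sum_{e'\in P_e}\pm\chi_{e'},
\]
where the sign records the direction in which $P_e$ traverses $e'$.

A circulation is determined by its values off the tree. Hence $\ell_e$ is the closed walk that crosses $e$ and returns along $P_e$, with consecutive endpoints in a common group joined by tree paths. Its support consists of $e$, of $P_e$, and of edges in the segments of the visited groups. Each group is visited by at most $(\gamma+1)k$ of these walks. It follows that each edge of the graph lies in $O(\gamma k)$ supports, and that all the $\ell_e$ can be written down in time $O(\gamma km)$.

The triangle inequality gives $\|\ell_e\|_w^2\le2(\gamma+1)^2h$. Each edge of $S'$ lies on at most $\gamma k$ paths, so Cauchy--Schwarz gives
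\begin{equation}\label{eq:round}
\sum_{e\in S}\chi_e\chi_e^\top\preceq2\sum_{e\in S}\ell_e\ell_e^\top+2\gamma^2k\sum_{e\in S'}\chi_e\chi_e^\top .
\end{equation}

\emph{Iteration.} Start with $S_0$ and $\alpha_0=1/a$. While $|S_i|>k$, apply one round to $S_i$, output the nonzero vectors $\sqrt{2\alpha_i}\,\ell_e$, and set $S_{i+1}=S_i'$ and $\alpha_{i+1}=2\gamma^2k\,\alpha_i$. When $|S_i|\le k$, output $\sqrt{\alpha_i}\,\chi_e$ for $e\in S_i$ and stop. By \eqref{eq:round}, the output of all the classes satisfies \eqref{eq:psd}.

Each round shrinks the set by a factor $k/(3\gamma)$, so there are $D\le1+\sqrt{\log m/\log\gamma}$ rounds. Each edge therefore lies in $O(D\gamma k)=m^{o(1)}$ supports per class. This proves (c) and the bound on the running time.

For (b), observe that $k$ cancels in the bound $\alpha_{i+1}|S_{i+1}|\le6\gamma^3\alpha_i|S_i|$. The total energy of the output of one class is thus at most
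\[
C\gamma^2(6\gamma^3)^D\,\frac{h|S_0|}{a}\le m^{o(1)}\sum_{e\in S_0}\frac{\|\chi_e\|_w^2}{w_e}.
\]
Sum over the classes and use the bound on the stretch.
\end{proof}

\section{Proofs from Section~\ref{sec:billiard}}\label{app:billiard}

\subsection{Proof of Proposition~\ref{prop:PI}}

Let $F$ be $1$-Lipschitz for $\|\cdot\|_M$. Write it in the independent variables $(x,g)$, as
\[
G(x,g)=F\bigl(x,(\lambda\psi_e(x_e)+g_e)_e\bigr).
\]
Then $\Var G\le\E\Var_gG+\E\Var_xG$. By \eqref{eq:dominate}, $G$ is $1$-Lipschitz in $g$. A product of standard exponentials has Poincar\'e constant $4$, so the first term is at most $4$.

For a tangent vector $v$ of $\cK$, inequality \eqref{eq:dominate} and Lemma~\ref{lem:psi}(i) give
\[
(\partial_vG)^2\le\sum_e\|v_e\|_e^2+\lambda^2\sum_e\ip{\nabla\psi_e}{v_e}^2
\le\Bigl(\frac{2L}\lambda\max_e\bar\kappa_e^2+\lambda\max_e\psi_e\Bigr)\,\lambda\,v^\top\nabla^2\Psi\,v .
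\]
Lemma~\ref{lem:marg} gives $\E\max_e\bar\kappa_e^2\le CL^2$. By (L1) and Lemma~\ref{lem:psi}(ii), the second term is at most $CL^3/\lambda$. Now apply (L2). \qed

\subsection{Proof of Proposition~\ref{prop:gap}}

Work in orthonormal coordinates for $\|\cdot\|_M$. Then $\dot q=p$ and $\dot p=-\nabla U$, where $U$ is the linear potential of $\tilde\mu$. Run the billiard in stationarity. Let $h\in L^2(\tilde\mu)$ have mean zero and norm one.

Solve $-\mathcal La=h$ with the Neumann condition, and put $v=\nabla a$. The Poincar\'e inequality gives $\E|v|^2\le\CPI$, and (L5) gives $\E\|\nabla v\|_{\rm F}^2\le1$. The normal trace of $v$ on $\partial\Omega$ vanishes. Define
\[
I(q,p)=\ip{v(q)}p,\qquad F(q,p)=\ip{v(q)}{\nabla U}-p^\top\nabla v(q)\,p .
\]
Since $p$ is standard Gaussian, we have $\E[F\mid q]=h(q)$ and $\E F^2=1+2\,\E\|\nabla v\|_{\rm F}^2\le3$. We claim that almost surely
\begin{equation}\label{eq:current}
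I_0-I_T=\int_0^TF_t\,dt .
\end{equation}

To see this, replace $v$ by a smooth compactly supported field $v'$. Then \eqref{eq:current} is the chain rule, up to a jump of size $2|\ip{v'}n\ip pn|$ at each collision, where $n$ is the unit normal. By the flux formula, the expected sum of these jumps is
\[
T\int_{\partial\Omega}|\ip{v'}n|\,\tilde\mu\,dS ,
\]
where $\tilde\mu$ also denotes the density. Let $\vartheta$ be a smooth cutoff function, and let $v'\to\vartheta v$ in $H^1$, with supports in a fixed compact set. The boundary term tends to zero by the trace theorem. The other terms converge in $L^2$ by stationarity. Letting $\vartheta\uparrow1$ with $|\nabla\vartheta|\to0$ proves \eqref{eq:current}.

Multiply \eqref{eq:current} by $h_0=h(q_0)$ and take expectations. Since $\E[h_0I_0]=0$ and $\E[h_tF_t]=1$,
\[
T=-\E[h_0I_T]+\int_0^T\E[(h_t-h_0)F_t]\,dt\le\sqrt{\CPI}+\sqrt3\int_0^T\|h_t-h_0\|_{L^2}\,dt .
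\]
For $T\ge2\sqrt{\CPI}$, Jensen's inequality gives $T^{-1}\int_0^T\E(h_t-h_0)^2dt\ge1/12$. The Dirichlet form of $\mathsf T$ at $h$ is one quarter of the left side. \qed

\section{Proof of Theorem~\ref{thm:sim}}\label{app:sim}

All events below refer to the true billiard trajectory, which is stationary.

\paragraph{Step 1: Bounds at all times.}
Let $\mathcal G$ be the event that $\|p\|_\infty\le L$ and $\max_er_e\le3L$ throughout $[0,t]$. We show that $\PP(\mathcal G^c)$ is negligible.

The momentum is affine between collisions. So it suffices to bound it at the times $0$ and $t$, and on both sides of every collision. At a fixed time, $\PP(\|p\|_\infty>L)\le2(\Gamma+4)m\,e^{-L^2/2}$. By \eqref{eq:flux} and Cauchy--Schwarz conditionally on $x$, the expected number of collisions at which the bound fails is at most
\[
CT\sum_e\sigma_e\,\PP(\|p\|_\infty>L)^{1/2},
\]
which is negligible.

By Lemma~\ref{lem:psi}(ii), outside a negligible event we have $r_e=\lambda\psi_e+g_e\le2L$ for all $e$ at all integer times. Since $\dot r_e$ is a coordinate of $p$, the bound $r_e\le3L$ follows at all times.

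\paragraph{Step 2: Safe walls are not hit.}
Suppose that $\mathcal G$ holds and that $e$ is safe for $[s,s+\tau]$. Write $\kappa=\kappa_e(x_e(s))$. Both $\|\dot x_e\|_e$ and $|\dot r_e|$ are at most $L\sigma_e$. By \eqref{eq:test}, during the window $x_e$ stays within distance $\frac12$ of $x_e(s)$ in the norm $\|\cdot\|_{x_e(s)}$. Then (B1) and (B3) give $|\frac{d}{ds}\phi_e|\le2\sqrt\nu\,\kappa L\sigma_e$ on the window. Since $\lambda\psi_e\le r_e\le3L$,
\[
|\dot g_e|\le|\dot r_e|+\frac{\lambda\psi_e}{L}\Bigl|\frac d{ds}\phi_e\Bigr|\le6\sqrt\nu\,L\sigma_e(1+\kappa).
\]
By \eqref{eq:test}, $g_e$ stays positive. By induction over the calls, on $\mathcal G$ the algorithm follows the true trajectory unless it declares failure.

\paragraph{Step 3: Failure is rare.}
On $\mathcal G$ we have $\psi_e\le3Lm$ at all times, so $\kappa_e\le e^{CL^2}$ by Lemma~\ref{lem:psi}(iii). At depth $J$, the left side of \eqref{eq:test} is therefore at most $\delta=2^{-J}e^{CL^2}<1$. Failure requires two slacks $g_e$ to be at most $\delta$ at one of $2^J$ fixed times. The slacks are independent exponentials, so this has probability at most $2^Jm^2\delta^2$. That is negligible when $C_1$ is large. Let $\mathcal E$ be the event that $\mathcal G$ holds and no failure occurs.

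\paragraph{Step 4: Running time.}
Consider a window at depth $j\le J$, and put $a=6\sqrt\nu L\sigma_eT2^{-j}\ge2^{-J}$. Since $g_e$ is exponential and independent of $x$, Lemma~\ref{lem:marg} gives
\[
\PP(e\text{ is not safe})\le\E\min\{1,a(1+\kappa_e)\}\le Ca\log(2+1/a)\le CJa .
\]
Sum this over the $2^j$ windows, the depths and the edges. The expected number of pairs of a window and an edge that is not safe for it is at most $CJ^2LT\sum_e\sigma_e$. Each such pair causes at most two tests at the next depth.

By \eqref{eq:flux}, the expected number of collisions is at most $CT\sum_e\sigma_e$. A test or a reflection costs $O(\Gamma)$, and we absorb the polylogarithmic cost of finding a collision time into $\Gamma$. The setup, the $m$ tests at the root and the output cost $O(\Gamma m)$. The theorem now follows from \eqref{eq:sigma}. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{app:cold}

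\paragraph{Step 1: Consecutive stages are close.}
Let $\mu\propto e^{-U}$ and $\mu'\propto e^{-U'}$ be consecutive in the schedule. Put $U_t=U+t(U'-U)$ and $A(t)=\log\int e^{-U_t}$. Then $A''(t)$ is the variance of $U'-U$ under the law proportional to $e^{-U_t}$. We claim that $A''(t)\le L^{-2}$ for $|t|\le2L$. There are three cases.
\begin{itemize}
\item For a step in $\lambda$, the weight of $\Psi$ in $U_t$ lies in $[\lambda/2,3\lambda/2]$, because $\lambda\ge1/m$. Lemma~\ref{lem:psi}(ii) gives $A''\le\frac{\lambda}{64L^2m}\cdot\frac{6m}{\lambda}$.
\item For a scaling step, the linear part of $U_t$ is $s\ip\theta x$ with $s\in[\frac12,\frac32]$. It equals $U_t-\Psi$, so (L3) and Lemma~\ref{lem:psi}(ii) bound its variance by $8m+6m$. Thus $A''\le\frac{4\cdot14m}{64L^2m}$.
\item For the replacement step in the second phase, $U'-U$ is within $1/L$ of a constant.
\end{itemize}
For $1\le k\le L$, it follows that
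\[
\log\E_\mu\Bigl(\frac{d\mu'}{d\mu}\Bigr)^k=A(k)-kA(1)+(k-1)A(0)\le\frac{k(k-1)}{2L^2},
\]
and the same holds with $\mu$ and $\mu'$ exchanged. Taking $k=2$ and $k=L$, we obtain in both directions
\begin{equation}\label{eq:close}
\chi^2(\mu'\,\|\,\mu)\le2L^{-2},\qquad\mu'\Bigl\{\frac{d\mu'}{d\mu}>e\Bigr\}\le e^{2-L}.
\end{equation}

\paragraph{Step 2: Centers.}
The average of $\lceil CL\rceil$ independent samples from either $\mu$ or $\mu'$ is a center for $\mu$, outside a negligible event. Indeed, (L4), Bernstein's inequality and \eqref{eq:cov} place each block of the average within local distance $\frac18$ of the mean of the sampled law. By \eqref{eq:cov}, \eqref{eq:close} and Cauchy--Schwarz, the means of $\mu$ and $\mu'$ are within local distance $C/L\le\frac14$ in every block. Now (B1) gives the first requirement for a center. The second follows from Lemma~\ref{lem:psi}(ii) and the convexity of $\psi_e$.

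\paragraph{Step 3: Updating a group.}
Suppose that the group to be updated consists of independent samples from the previous law $\mu'$. Suppose also that the other group is independent of it, and consists of independent samples from $\mu$ or from $\mu'$. Condition on the other group and on the frame. By Step 2, we may assume that the center is valid.

The lifted starting law has the same density ratio to $\tilde\mu$ as $\mu'$ has to $\mu$. By Propositions~\ref{prop:PI} and~\ref{prop:gap} and by \eqref{eq:close}, after $\lceil CL\rceil$ exact steps each chain has a law within $e^{-L}$ of $\tilde\mu$. This holds for every valid center and frame. So, up to negligible error in total variation, the new group consists of independent samples from $\mu$ and is independent of the other group.

By \eqref{eq:close}, the starting law is at most $e\,\tilde\mu$ after removing a negligible part, and the exact kernel preserves this domination. Theorem~\ref{thm:sim} therefore applies to every step, with its bounds multiplied by $e$. Outside a negligible event the simulation is exact, and the expected cost is $\lambda^{-1/2}m^{1+o(1)}L^{O(1)}$. This includes the cost of building the frame.

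\paragraph{Step 4: The two ends.}
The initial proposal has $\E\sum_\zeta\omega_\zeta\le1/(25R)$. With probability at least $24/25$, every flow and every $y_e$ is thus within $1/R$ of its reference value, and the proposal lies in $\cK$. Given that it lies in $\cK$, its law is $\mu_{0,\theta_0}$. By Lemma~\ref{lem:psi}(ii), it is then accepted with constant probability.

At the end, each sample of $\mu_{1/m,\theta_\star}$ is accepted with probability at least $e^{-2}$. An accepted sample has density proportional to
\[
\min\{1,e^{2-\Psi/m}\}\,\mu_{0,\theta_\star}.
\]
By Lemma~\ref{lem:psi}(ii), this law is within negligible distance of $\mu_{0,\theta_\star}$. By \eqref{eq:marginal}, the flow marginal of $\mu_{0,\theta_\star}$ is within $\eps/10$ of $\pi$.

\paragraph{Step 5: Conclusion.}
Apply Step 3 inductively, coupling the groups with exact independent samples after every update. All exceptional events together have negligible probability. By \eqref{eq:total}, the expected cost outside these events is at most $N=m^{3/2+o(1)}L^{O(1)}$.

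Stop the algorithm after $10N/\eps$ operations, and return $f^0$ if it is stopped or fails. By Markov's inequality, this changes the output with probability at most $\eps/10$ plus a negligible amount. For large $C_0$, the total error is at most $\eps$ and the expected cost is at most $2N$. \qed

\section{Proofs from Section~\ref{sec:count}}\label{app:count}

\begin{proof}[Proof of Theorem~\ref{thm:vol}]
Let $U_0,\dots,U_K$ be the potentials of the schedule, and let $Z_i=\int_\cK e^{-U_i}$. Here $K=O(L^2\sqrt m)$. We write the desired quantity as a product of expectations.
\begin{itemize}
\item $Z_0$ equals $(2/\beta^2)^{n_0}$ times the acceptance probability of the initial proposal.
\item $Z_{i+1}/Z_i$ is the mean of $e^{U_i-U_{i+1}}$ at stage $i$.
\item By \eqref{eq:marginal} and Lemma~\ref{lem:psi}(ii), $W^{n_0}Z/Z_K$ is, within a factor $1\pm\eps/4$, the mean of $\min\{e^{\Psi/m},e^2\}$ at stage $K$.
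\end{itemize}
Each of these variables has relative variance $O(1)$, by \eqref{eq:close} and Step 4 of Appendix~\ref{app:cold}.

Put $s=\lceil CK/\eps^2\rceil$. Estimate the first factor from $s$ proposals. For each stage, use a separate run of the annealing algorithm to obtain a center and a sample independent of it. Then average the relevant variable along $s$ further steps of $\mathsf T$.

Up to negligible error in total variation, these chains are independent, stationary and simulated exactly. By Proposition~\ref{prop:gap}, each average is unbiased with relative variance $O(1/s)$. The product has relative variance at most $(1+C/s)^{K+2}-1\le\eps^2/100$, and Chebyshev's inequality applies.

The separate runs cost $K\,m^{3/2+o(1)}L^{O(1)}$. By \eqref{eq:total}, the averages cost $s\,m^{3/2+o(1)}L^{O(1)}$. Stopping at a constant mult of the expected cost gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:int}]
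Let $\cP^+$ and $\cP^-$ be obtained by relaxing and tightening every bound by $m/2$. After a shift of the flows, $\cP^+$ has the form \eqref{eq:target}. Sample uniformly from $\cP^+$, round the flows off a spanning forest to the nearest integers, and solve for the remaining flows. Accept if the result lies in $\cP$.

The result is integral, and rounding changes each flow by at most $m/2$. So the preimage of every integer point of $\cP$ is a unit cube contained in $\cP^+$, and an accepted point is uniform. Every point of $\cP^-$ is accepted. Dilating $\cP$ about $f^0$ by the factors $1\pm\frac1{2m}$ shows that
\[
\frac{\operatorname{vol}\cP^-}{\operatorname{vol}\cP^+}\ge\Bigl(\frac{2m-1}{2m+1}\Bigr)^m\ge\frac13 .
\]
The number of integer points equals $\operatorname{vol}\cP^+$ times the acceptance probability, which $O(\eps^{-2})$ trials estimate to sufficient accuracy. Apply Theorems~\ref{thm:main} and~\ref{thm:vol} with accuracy $c\,\eps$.
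\end{proof}

\end{document}
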